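\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand\R{{\mathbf R}}
\renewcommand\P{{\mathbf P}}
\newcommand\E{{\mathbf E}}
\newcommand\CG{{\mathcal G}}
\newcommand\CP{{\mathcal P}}
\newcommand\CF{{\mathcal F}}
\newcommand\CM{{\mathcal M}}
\newcommand\eps{\varepsilon}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}

\begin{document}

\title{On the antimagic labeling of large connected graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that any $m$ distinct positive numbers can be placed on the $m$ edges of a sufficiently large connected graph so that the vertex sums are pairwise distinct. In particular, the antimagic conjecture of Hartsfield and Ringel holds for all but finitely many graphs. The argument combines an inverse result about colliding sums with a count of the structures it produces.
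\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a simple graph with $n$ vertices and $m$ edges. A labeling $f$ of its edges by real numbers gives each vertex the sum
$$s_f(v):=\sum_{e\ni v}f(e).$$
The graph is \emph{antimagic} if $s_f$ is injective for some bijection $f:E(G)\to\{1,\dots,m\}$. In 1990, Hartsfield and Ringel \cite{HR} proposed the following.

\begin{conjecture}\label{conj:HR}
Every connected graph with at least three vertices is antimagic.
\end{conjecture}

Alon, Kaplan, Lev, Roditty and Yuster \cite{AKLRY} verified the conjecture under the minimum degree condition
$$\delta(G)\ge C\log n.$$
Eccles \cite{Ec} weakened this condition to
$$m\ge Cn,$$
where again $C$ is a large absolute constant.

For sparser graphs, the known results require special structure. Regular graphs were settled by Cranston, Liang and Zhu \cite{CLZ} for odd degree, and by B\'erczi, Bern\'ath and Vizer \cite{BBV} and Chang, Liang, Pan and Zhu \cite{CLPZ} in general. Trees with at most one vertex of degree two are antimagic by work of Kaplan, Lev and Roditty \cite{KLR}, completed by Liang, Wong and Zhu \cite{LWZ}. So are caterpillars \cite{LMST}. To our knowledge, the conjecture has remained open even for large trees.

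One can also vary the labels. Matamala and Zamora \cite{MZ} call a graph \emph{universal antimagic} if $\{1,\dots,m\}$ can be replaced by any set of $m$ positive numbers. They established this property for several classes, including paths, cycles and split graphs. We show that every large connected graph has it.

\begin{theorem}[Main result]\label{thm:main}
There is an absolute constant $n_0$ with the following property. Let $G$ be a connected graph with $n\ge n_0$ vertices and $m$ edges, and let $L$ be a set of $m$ positive real numbers. Then there is a bijection $f:E(G)\to L$ for which $s_f$ is injective.
\end{theorem}

Thus Conjecture \ref{conj:HR} holds for $n\ge n_0$. We do not estimate $n_0$, and the proof says nothing about the finitely many graphs below it.

Positivity cannot be dropped: consider a star whose labels add up to one of the labels. Nor can connectivity, since a disjoint union of two or more paths with two edges is not antimagic.

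Section \ref{sec:tools} describes the method and its two external ingredients. Section \ref{sec:lemmas} prepares the graph and the labels, and Section \ref{sec:proof} proves Theorem \ref{thm:main}.

\medskip
{\bf Notation.} Asymptotic notation refers to a parameter $N\to\infty$, which from Section \ref{sec:lemmas} on is the number of non-pendant edges. All estimates are uniform in $G$ and $L$. An event holds \emph{with overwhelming probability} if it fails with probability $N^{-\omega(1)}$.

\section{The main tools}\label{sec:tools}

Place the elements of $L=\{a_1,\dots,a_m\}$ on the edges uniformly at random. The sum at a vertex of degree $k$ is then distributed as $\sum_i a_ix_i$, where $(x_1,\dots,x_m)$ is a uniform $(0,1)$ vector with exactly $k$ ones. Collisions are therefore governed by
$$\rho_k^\ast(L):=\sup_t\P\Big(\sum_i a_ix_i=t\Big).$$

Nguyen \cite{Ng} studied this quantity for $k=m/2$ in order to show that a random matrix with such rows is almost surely non-singular. His argument, which builds on the inverse Littlewood--Offord theory of Tao and Vu \cite{TV}, has two parts. A likely coincidence forces an additive structure, which should be sought up to translation because the number of summands is fixed. The possible structures are then shown to be few enough for a union bound.

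Our proof also has two parts, but with a different inverse statement. The one in \cite{Ng} concerns long sums and places most of $L$ in a generalized arithmetic progression, whereas here $k$ may be $2$ and $L$ may be a progression from the start. Our structure is instead a relation between the labels and the set $\Sigma$ of vertex sums.

\begin{itemize}
\item (Inverse Step) Suppose that no rearrangement of boundedly many labels removes a collision without creating another. Then either twelve translates of $\pm\Sigma$ cover a label of almost every member of a certain family of small subgraphs, or many partial vertex sums are equal.
\item (Counting Step) Only polynomially many such obstructions need to be considered. There is a labeling with few collisions which is far from all of them.
\end{itemize}

Several ideas are borrowed. Anti-concentration was applied to antimagic labelings in \cite{AKLRY}. Repairing a random arrangement by local exchanges is the strategy of Pham and Sauermann \cite{PS} for Graham's rearrangement conjecture. Semi-random labelings with a non-uniform distribution appear in \cite{AAGH}, and setting aside a random reservoir is standard in the absorption method \cite{RRS}.

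In a tree, $n=m+1$. The trivial bound $\rho_k^\ast\le 1/(m-k+1)$ thus allows a value to be taken about once on average, which leaves no room for a reservoir. For $k=2$ this bound is essentially attained when $L$ is symmetric. Our first tool removes the peak by correlating the two summands.

For a finite set $A\subset\R$, let $A^-$ consist of its $\lfloor|A|/2\rfloor$ smallest elements, and let $A^+:=A\setminus A^-$.

\begin{lemma}[Flattening]\label{lem:flat}
Let $A,B\subset\R$ be finite sets whose sizes tend to infinity. Let $\eps,\eps'$ be uniform random signs which agree with probability $2/3$. Given the signs, let $\xi$ and $\xi'$ be independent and uniform on $A^{\eps}$ and $B^{\eps'}$. Then
$$\sup_t\P(\xi+\xi'=t)\le\Big(\frac13+o(1)\Big)\Big(\frac1{|A|}+\frac1{|B|}\Big).$$
\end{lemma}

\begin{proof}
Let $r_{\eps\eps'}$ count the solutions of $a+b=t$ in $A^\eps\times B^{\eps'}$. Every element of $A^-+B^-$ is smaller than every element of $A^++B^+$, so one of $r_{--},r_{++}$ vanishes. Say $r_{++}=0$; the other case is symmetric. The probability is then
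$$\frac{4+o(1)}{6|A||B|}\big((r_{--}+r_{-+})+(r_{--}+r_{+-})\big),$$
and the two inner brackets are at most $|A^-|$ and $|B^-|$.
\end{proof}

Our second tool is a form of the R\"odl nibble due to Ehard, Glock and Joos.

\begin{theorem}[{\cite[Theorem 1.2]{EGJ}}]\label{thm:EGJ}
Let $0<\delta<1$, $r\ge2$ and $\eps=\delta/(50r^2)$, and let $\Delta$ be sufficiently large. Let $H$ be an $r$-uniform hypergraph with degrees at most $\Delta$, codegrees at most $\Delta^{1-\delta}$, and at most $\exp(\Delta^{\eps^2})$ edges. Given at most $\exp(\Delta^{\eps^2})$ non-negative weight functions $\omega$ on $E(H)$, there is a matching $\CM$ such that
$$\omega(\CM)=(1\pm\Delta^{-\eps})\,\omega(E(H))/\Delta$$
for each given $\omega$ with $\omega(E(H))\ge\Delta^{1+\delta}\max_e\omega(e)$.
\end{theorem}

We use it in fractional form. If the edges of a hypergraph carry weights $w\ge0$, the \emph{load} of a vertex, or of a pair of vertices, is the total weight of the edges containing it.

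\begin{corollary}\label{cor:match}
Let $H$ be a weighted hypergraph, possibly with repeated edges, with $N^{O(1)}$ vertices and edges. Assume that every edge has between $2$ and $O(1)$ vertices, that vertex loads are at most $1+o(1)$, and that pair loads are at most $N^{-1/4}$. Given $N^{O(1)}$ sets $Z\subset E(H)$ with $w(Z)\ge\sqrt N$, there is a matching containing at least $(1-o(1))w(Z)$ edges from each of them.
\end{corollary}

\begin{proof}
Keep each edge $e$ independently with probability $N^{1/4}w(e)\le1$. By Chernoff's bound, there is an outcome in which the degrees are at most $\Delta=(1+o(1))N^{1/4}$, the codegrees are at most $\log^2N$, and each $Z$ keeps at least $(1-o(1))N^{1/4}w(Z)$ edges. Add new private vertices to the edges to make the hypergraph uniform and simple. Now apply Theorem \ref{thm:EGJ}, with $\delta=1/2$, to the indicator functions of the sets $Z$.
\end{proof}

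We also use the bounded differences inequality \cite{McD} in two forms. If a function of independent variables changes by at most $c_i$ with the $i$-th variable, then it deviates from its mean by more than $\lambda$ with probability at most $2\exp(-2\lambda^2/\sum c_i^2)$. If a function of independent uniform permutations, of total length $O(N)$, changes by $O(1/N)$ under a transposition, then it is within $N^{-1/3}$ of its mean with overwhelming probability.

\section{Further supporting lemmas}\label{sec:lemmas}

\subsection{Removing the leaves}
Theorem \ref{thm:main} is trivial for stars, so assume that $G$ is not a star. Let $V$ be the set of vertices of degree at least two, let $E_1$ be the set of edges inside $V$, and put $N:=|E_1|$. The graph $(V,E_1)$ is connected, $N\ge1$, and $|V|\le N+1$.

For each $v\in V$ lying in only one edge of $E_1$, choose one pendant edge at $v$. Let $E_2$ be the set of chosen edges, and put $E:=E_1\cup E_2$. We identify an edge of $E$ with the set of its endpoints in $V$. Each $v\in V$ lies in at least two edges of $E$, of which at most one is in $E_2$. Two distinct edges share at most one vertex.

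\begin{lemma}\label{lem:small}
For every $N_0$, the conclusion of Theorem \ref{thm:main} holds if $N<N_0$ and $n$ is sufficiently large in terms of $N_0$.
\end{lemma}

\begin{proof}
Write $E=\{e_1,\dots,e_q\}$, where $q\le2N_0$. Put $r_0=1$ and $r_i=3r_{i-1}+N_0^2$. For large $n$, some $z\in V$ has at least $r_q$ pendant edges outside $E$. Set aside $r_q-q$ of them. These edges and $E$ will share the $r_q$ largest labels. Place the other labels on the other edges arbitrarily.

The sums on $V$ are now affine functions of the labels on $E$:
$$s(z)=\mathrm{const}-\sum_{e\in E,\,z\notin e}f(e),\qquad s(v)=\mathrm{const}+\sum_{e\in E,\,v\in e}f(e)\quad(v\ne z).$$
The difference of any two of them is non-constant.

For $i=1,\dots,q$, give $e_i$ a label which is among the $r_i$ largest but not among the $r_{i-1}$ largest. Each difference whose last variable is $f(e_i)$ vanishes for at most one choice. If $e_i$ is the last edge at some $v\neq z$, we also require $s(v)\notin L$. Since $s(v)$ exceeds the label of an earlier edge at $v$, this excludes at most $r_{i-1}$ choices. In total fewer than $2r_{i-1}+N_0^2$ choices are excluded, so the process can be completed.

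The largest label ends up on an edge at $z$, so $s(z)\notin L$ as well. Hence the sums on $V$ differ from one another and from the sums at the leaves, which are distinct elements of $L$.
\end{proof}

From now on $N$ is large. Let $L_1$ consist of the $N$ largest labels, and let $L_2$ consist of any $|E_2|$ other labels. Place the remaining labels on the edges outside $E$ once and for all, and let $b_v$ be their sum at $v$. A \emph{labeling} will mean a map $f$ sending $E_j$ bijectively to $L_j$ for $j=1,2$. Thus
$$s_f(v)=b_v+\sum_{e\in E,\,v\in e}f(e)\qquad(v\in V).$$
The sums at the leaves are distinct and smaller than $\min L_1$, while those on $V$ are at least $\min L_1$. It therefore suffices to make $s_f$ injective on $V$.

Given an integer $D$, call $v\in V$ \emph{low} if it lies in at most $D$ edges of $E$, and \emph{high} otherwise.

\subsection{Frames}
The repairs will take place in small subgraphs, which we now define. At each $v\in V$, fix a cyclic permutation $\tau_v$ of the edges of $E$ containing $v$. It has no fixed point.

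For $h_0=\{z,z'\}\in E_1$, put $h_1:=\tau_z(h_0)$. If $h_1=\{z,y\}\in E_1$, put $h_2:=\tau_y(h_1)$; note that $z\notin h_2$. If $h_1\in E_2$, put $h_2:=h_1$. Define $h_3,h_4$ in the same way from $z'$. We call $g=(h_0,\dots,h_4)$ the \emph{frame} of $h_0$ and write $h_i(g)$ for its entries. The edges $h_1,\dots,h_4$ need not be distinct, but they all differ from $h_0$. The construction ensures the following.

\begin{itemize}
\item[(S)] If $z\in h_0$ and $y\in V\setminus\{z\}$, then one of $h_1,\dots,h_4$ contains $z$, and one of them contains exactly one of $z,y$.
\end{itemize}

For a family $\CG$ of $M$ frames, put $C_i:=\bigcap_{g\in\CG}h_i(g)$. Call $\CG$ \emph{$\eta$-regular} if its frames are pairwise edge-disjoint and, for each $0\le i\le4$,
\begin{itemize}
\item the edges $h_i(g)$ lie all in $E_1$ or all in $E_2$;
\item each vertex outside $C_i$ lies in $h_i(g)$ for at most $\eta M$ frames $g$.
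\end{itemize}

\begin{lemma}\label{lem:frames}
Let $0<\eta,\gamma<1$. There exist an integer $D=O_{\eta,\gamma}(1)$ and an $\eta$-regular family of $M\ge\eta^{10}N/(1000D)$ frames such that no two of the frames share a low vertex, and at most $\gamma M/2$ vertices are high.
\end{lemma}

\begin{proof}
Let $n_D$ be the number of high vertices for the threshold $D$. Then $\sum_{D\ge1}n_D\le2|E_1|+|E_2|\le4N$. As the harmonic series diverges, some $D=O_{\eta,\gamma}(1)$ satisfies $n_D\le\gamma\eta^{10}N/(2000D)$.

Since the maps $\tau_v$ are invertible, each edge belongs to at most five frames. A frame has at most five edges and six vertices, so it shares an edge or a low vertex with at most $20+30D$ others. We can therefore choose at least $N/(51D)$ frames with no such overlaps. At least $1/16$ of them agree on which entries lie in $E_2$; keep those.

Suppose that some vertex lies in $h_i(g)$ for more than an $\eta$-fraction of the current frames, but not for all of them. Then keep only the frames for which it does. This enlarges $C_i$, so it happens at most ten times.
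\end{proof}

\subsection{A random labeling with room to spare}
Let $D=O(1)$, and let $T$ be the set of all values $s_f(v)$, where $v$ is low and $f$ is any labeling. Note that $|T|\le N^{O(1)}$.

\begin{lemma}\label{lem:slack}
Let $F\subset E$ be such that each $F\cap E_j$ is empty or has size $\Omega(N)$. We can partition $E$ into at most four parts $E^c$, and $L_1\cup L_2$ into parts $L^c$ with $|L^c|=|E^c|$, so that the following hold.
\begin{itemize}
\item For each $c$ there is $j$ with $E^c\subset E_j$ and $L^c\subset L_j$.
\item Each $F\cap E^c$ is empty or has size $\Omega(N)$.
\item If $f$ is uniform among the labelings mapping each $E^c$ onto $L^c$, then
$$\sup_t\sum_{v\text{ low}}\P(s_f(v)=t)\le1-\frac1{90}+o(1).$$
\end{itemize}
\end{lemma}

\begin{proof}
Split $L_1$ into $L_1^-$ and $L_1^+$. Split $L_2$ in the same way if $|E_2|\ge2N/3$, and leave it whole otherwise.

We first choose some disjoint pairs of edges. If $|V|\le0.9N$, choose none. Otherwise, if $|E_2|\ge2N/3$, consider the two edges at each vertex covered by $E_2$; if $|E_2|<2N/3$, consider two edges of $E_1$ at each vertex not covered by $E_2$. In either case we have at least $N/5$ pairs with distinct centers, each overlapping at most two others. Keep at least $N/15$ disjoint pairs.

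Give a uniform random sign to each edge whose label set was split. The signs within a chosen pair agree with probability $2/3$, and the signs are otherwise independent. Given the signs, let $\xi_e$ $(e\in E)$ be independent and uniform on the corresponding parts of $L_1$ and $L_2$. Put
$$\mu(t):=\sum_{v\text{ low}}\P\Big(b_v+\sum_{e\ni v}\xi_e=t\ \Big|\ \text{signs}\Big).$$

If $v$ is not the center of a pair, the variables $\xi_e$ at $v$ are independent. One of them belongs to an edge of $E_1$, so $v$ contributes at most $(1+o(1))/N$ to $\E\mu(t)$. A center contributes at most $(5/6+o(1))/N$, by Lemma \ref{lem:flat}. Since $|V|\le N+1$, in all cases
$$\E\mu(t)\le1-\tfrac1{90}+o(1).$$

Changing one sign changes $\mu(t)$ by $O(1/N)$. By bounded differences, we can fix the signs so that $\mu(t)\le1-\frac1{90}+o(1)$ for all $t\in T$, and so that they are balanced up to $N^{2/3}$ on each signed set $E_j$ and on $F\cap E_j$. Flip $O(N^{2/3})$ signs to make the sign classes match the parts of the label sets in size. This changes each $\mu(t)$ by $o(1)$, and it defines the sets $E^c$.

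Finally, a low vertex has at most one edge in $E_2$, and its other $O(1)$ edges draw their labels from parts of size at least $\lfloor N/2\rfloor$. Sampling without replacement therefore increases each probability by a factor of at most $1+o(1)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

A \emph{collision} of a labeling $f$ is a pair of vertices of $V$ with the same sum. A labeling $f'$ \emph{improves} $f$ if its collisions form a proper subset of those of $f$. In that case $s_{f'}$ takes more values on $V$ than $s_f$ does.

A \emph{test} is a list of at most twelve triples $(i,\sigma,a)$, where $0\le i\le4$, $\sigma=\pm1$ and $a\in\R$. For a labeling $f$ and a set $X\subset\R$, a frame $g$ \emph{passes the test for $(f,X)$} if
$$a+\sigma f(h_i(g))\notin X$$
for every triple on the list. We say that $g$ has \emph{partial sum $a$ in position $i$} if
$$s_f(v)-f(h_i(g))=a\quad\text{for some }v\in h_i(g).$$
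For given $i$ and $a$, a vertex $v$ can witness this for at most one member of an edge-disjoint family, because the labels are distinct.

\begin{lemma}[Inverse Step]\label{lem:inverse}
For each $0<\alpha<1$ there exist $0<\eta<\alpha$ and $K\ge1$ with the following property. Let $\CG$ be an $\eta$-regular family of $M\ge2/\eta$ frames. Let $f$ be a labeling which has a collision and cannot be improved by changing at most $K$ labels. Then at least one of the following holds.
\begin{itemize}
\item[(a)] Some test is passed for $(f,s_f(V))$ by fewer than $\alpha M$ frames of $\CG$.
\item[(b)] More than $\eta M$ frames of $\CG$ have the same partial sum in the same position.
\end{itemize}
\end{lemma}

We now fix the constants. Put
$$\beta:=1/100,\qquad\alpha:=\beta^{12}/4,$$
take $\eta$ and $K$ from Lemma \ref{lem:inverse}, and put $\gamma:=\eta/(40K)$. Let $D$, $\CG$ and $M=|\CG|$ be given by Lemma \ref{lem:frames}. Then $D=O(1)$ and $M=\Omega(N)$, with absolute implied constants.

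\begin{lemma}[Counting Step]\label{lem:count}
For large $N$ there exist a labeling $f_0$ and a set $X\subset\R$ such that
\begin{itemize}
\item[(i)] all but at most $\gamma M$ vertices of $V$ have pairwise distinct sums lying in $X$;
\item[(ii)] every test is passed for $(f_0,X)$ by at least $2\alpha M$ frames of $\CG$;
\item[(iii)] at most $\gamma M$ frames of $\CG$ have any given partial sum in any given position.
\end{itemize}
\end{lemma}

We first deduce the theorem from these two lemmas.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:small} we may take $N$ to be large. Starting from $f_0$, make improvements that change at most $K$ labels each, for as long as possible. By (i), the process stops after at most $\gamma M$ steps. The final labeling $f$ differs from $f_0$ on at most $K\gamma M$ edges, and these cover at most $2K\gamma M$ vertices. In particular,
$$|s_f(V)\setminus X|\le(2K+1)\gamma M.$$

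For a given triple $(i,\sigma,a)$, each number equals $a+\sigma f(h_i(g))$ for at most one $g\in\CG$. By (ii), every test is therefore passed for $(f,s_f(V))$ by at least
$$2\alpha M-K\gamma M-12(2K+1)\gamma M\ge\alpha M$$
frames. By (iii), at most $(2K+1)\gamma M\le\eta M$ frames have a given partial sum in a given position under $f$. Both alternatives of Lemma \ref{lem:inverse} fail, so $f$ has no collision.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:count}]
We fix some labels at random and choose the others by means of a hypergraph matching.

\medskip
{\bf Step 1: blocks.} Let $F_0$ be the set of edges of the frames of $\CG$. Let $F_1\subset E_1$ be a minimal set covering all low vertices not covered by $F_0$. Call the edges of $F:=F_0\cup F_1$ \emph{free}. Each $F\cap E_j$ is empty or has at least $M$ elements.

Join two free edges if they lie in the same frame of $\CG$ or share a low vertex, and call the resulting components \emph{blocks}. By minimality, each edge of $F_1$ has an endpoint lying in no other free edge. Hence a block is either a frame together with the edges of $F_1$ at its low vertices, or a star of at most $D$ edges of $F_1$. So each block has $O(1)$ edges and contains at most one frame. Each low vertex lies on exactly one block.

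\medskip
{\bf Step 2: the labels outside $F$.} Let $f$ be the random labeling of Lemma \ref{lem:slack}. The \emph{statistics} of a block are the labels of its edges and the sums at its low vertices. Define three counts:
\begin{itemize}
\item $Y(t)$ is the number of low vertices with sum $t$;
\item $Y(t,t')$ is the number of ordered pairs of different statistics of a common block which take the values $t$ and $t'$;
\item $Y_0$ is the number of collisions between low vertices of a common block.
\end{itemize}
Let $\CF$ denote the restriction of $f$ to $E\setminus F$.

\begin{claim}\label{claim:fix}
There is a value of $\CF$ such that, for all $t,t'\in T\cup L_1\cup L_2$,
$$\E(Y(t)|\CF)\le1-\beta,\qquad\E(Y(t,t')|\CF)=O(N^{-1/3}),\qquad\E(Y_0|\CF)\le\sqrt N.$$
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:fix}]
Call the sets $E^c\cap F$ and $E^c\setminus F$ \emph{classes}, and let $p(e)$ be the size of the class of $e$. Then $\sum_{e\in E}1/p(e)\le8$, and $p(e)=\Omega(N)$ when $e$ is free. Let $\CP$ record the set of labels on each class; it is determined by $\CF$.

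Given $\CP$ and the labels of $O(1)$ other edges, the label $f(e)$ takes any value with probability $O(1/p(e))$. Each statistic involves a free edge. It therefore takes any value with probability $O(1/N)$, whether we condition on $\CP$ or on $\CF$.

Of two different statistics of a block, one involves an edge $e'$ which the other does not. Given $\CP$, they take prescribed values with probability $O(1/(Np(e')))$, and they are equal with probability $O(1/p(e'))$. Each $e'$ arises from $O(1)$ pairs, so
\begin{equation}\label{eq:pairs}
\E(Y(t,t')|\CP)=O(1/N),\qquad\E(Y_0|\CP)=O(1).
\end{equation}
Also, for every label $x$,
\begin{equation}\label{eq:influence}
\sum_{v\text{ low}}\ \sum_{e\ni v}\P\big(f(e)=x,\ s_f(v)=t\,\big|\,\CP\big)=O(1/N).
\end{equation}
Indeed, the terms with $e$ free are covered by \eqref{eq:pairs}, and each other term is $O(1/(Np(e)))$.

Exchanging two labels $x,x'$ affects only the sums at vertices incident with these labels. So \eqref{eq:influence}, applied before and after the exchange, shows that $\E(Y(t)|\CP)$ changes by $O(1/N)$ under a transposition of $f$. With overwhelming probability it is thus at most $1-\frac1{90}+o(1)$.

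Now condition on $\CP$. A transposition within a class outside $F$ affects at most four blocks. Each block contributes $O(1/N)$ to $\E(Y(t)|\CF)$ and to $\E(Y(t,t')|\CF)$. With overwhelming probability, these quantities are therefore within $N^{-1/3}$ of their means given $\CP$. A union bound over $t,t'$, together with Markov's inequality for $\E(Y_0|\CF)$, proves the claim.
\end{proof}

Fix such an $\CF$. Define a hypergraph $H$ whose vertex set is the disjoint union of the set of blocks, the set of unused labels, and $T$. Take a block $B$ and an assignment $\phi$ of labels to $B$ such that
$$w(\phi):=\P(f|_B=\phi\,|\,\CF)>0.$$
This assignment determines the sums at the low vertices of $B$. If they are distinct, include a hyperedge of weight $w(\phi)$ consisting of $B$, the labels used, and these sums.

Blocks and labels have load at most $1$. By Claim \ref{claim:fix}, elements of $T$ have load at most $1-\beta$, and the omitted assignments have total weight at most $\sqrt N$. All pair loads are $O(N^{-1/3})$: this follows from the claim for pairs containing no block, and a pair containing a block has load $O(1/N)$.

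For $a\in\R$ and $\sigma=\pm1$, call a hyperedge \emph{$(\sigma,a)$-degenerate} if it contains a label $x$ and the sum $a+\sigma x$. Adding the pair loads over $x$ gives
\begin{equation}\label{eq:degenerate}
w\big(\{(\sigma,a)\text{-degenerate hyperedges}\}\big)=O(N^{2/3}).
\end{equation}

\medskip
{\bf Step 3: the reservoir and the union bound.} Put each element of $T$ into $X$ independently with probability $1-\beta$. If $\phi$ has $j$ sums, set
$$w'(\phi):=(1-\beta)^{-j}w(\phi)$$
when all of them lie in $X$, and delete $\phi$ otherwise. Counting a deleted hyperedge as having weight zero, we have $\E w'(\phi)=w(\phi)$ and $w'(\phi)=O(w(\phi))$.

The new load of a block or a label has mean at most $1$. The same is true for $t\in T$, conditionally on $t\in X$. The influence of any other element of $T$ on such a load is at most a constant times the corresponding pair load. The influences thus have sum $O(1)$ and maximum $O(N^{-1/3})$. With overwhelming probability, all new loads are at most $1+N^{-1/10}$.

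We track the following sets of hyperedges. The set $Z_{\rm all}$ contains all of them, and $Z_{\rm fr}$ contains those whose block contains a frame. For a test $\theta$, the set $Z_\theta\subset Z_{\rm fr}$ contains those whose labels make the frame pass $\theta$ with respect to $X$.

A triple $(i,\sigma,a)$ with $a\notin T-\sigma(L_1\cup L_2)$ imposes no condition, since $X\subset T$. Hence \emph{only $N^{O(1)}$ tests need to be considered}, however large the set of possible sums at high vertices may be.

Fix $\theta$, and suppose that $\phi\in Z_{\rm fr}$ is not $(\sigma,a)$-degenerate for any triple of $\theta$. The numbers tested are then different from the sums of $\phi$, so the expected contribution of $\phi$ to $w'(Z_\theta)$ is at least $\beta^{12}w(\phi)$. By \eqref{eq:degenerate},
$$\E w'(Z_\theta)\ge\beta^{12}M-o(N).$$

The influence of $t\in T$ on $w'(Z_\theta)$ is at most a constant times the total load of $t$ and of the at most twelve labels $\sigma(t-a)$. These influences are $O(1)$ each and have sum $O(N)$. The same is true for $w'(Z_{\rm all})$ and $w'(Z_{\rm fr})$. Each of these weights is therefore within $N^{2/3}$ of its mean with overwhelming probability. By the union bound, we can fix $X$ so that the load bounds hold and
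$$w'(Z_{\rm all})\ge\#\{\text{blocks}\}-o(N),\qquad w'(Z_{\rm fr})\ge M-o(N),$$
$$w'(Z_\theta)\ge\beta^{12}M-o(N)\quad\text{for every test }\theta.$$
For $a\in T-(L_1\cup L_2)$, let $Z_a$ consist of the hyperedges of $Z_{\rm fr}$ that are not $(1,a)$-degenerate. By \eqref{eq:degenerate}, $w'(Z_a)\ge M-o(N)$.

\medskip
{\bf Step 4: the matching.} Apply Corollary \ref{cor:match} to $w'$ and to the sets $Z_{\rm all}$, $Z_\theta$ and $Z_a$. The matching assigns distinct labels to all but $o(N)$ blocks. It gives the low vertices of these blocks distinct sums in $X$. Extend this assignment and $\CF$ arbitrarily to a labeling $f_0$.

There are at most $\gamma M/2$ high vertices, so (i) holds. The sets $Z_\theta$ give (ii), because $\beta^{12}=4\alpha$. The sets $Z_a$ show that low vertices witness any given partial sum for only $o(N)$ frames. In a given position, high vertices witness it for at most $\gamma M/2$ frames. This gives (iii).
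\end{proof}

We finish with the Inverse Step, which is deterministic. Its proof removes a collision by one exchange of labels, and then undoes the damage by at most four cyclic shifts.

\begin{proof}[Proof of Lemma \ref{lem:inverse}]
Choose $r\ge2$ with $(1-\alpha)^{r-1}\le\alpha^2/16$, put $K:=2+4(r+1)$, and let $\eta$ be sufficiently small in terms of $\alpha$ and $r$. We assume that (a) and (b) both fail, and we construct an improvement of $f$. Write $\Sigma:=s_f(V)$ and $x_i(g):=f(h_i(g))$. All frames below belong to $\CG$.

\medskip
{\bf Step 1: mobile frames.} For $1\le i\le4$, let
$$A_i(g):=\{g':\ s_f(v)-x_i(g)+x_i(g')\notin\Sigma\ \text{ for all }v\in h_i(g)\}.$$
Membership of $A_i(g)$ is a test with at most two triples. As (a) fails, $|A_i(g)\cap A_i(g')|\ge\alpha M$ for all $g,g'$.

Let $P_i$ be the Markov chain that moves from $g$ to a uniform element of $A_i(g)$, and let $\pi_i$ be a stationary distribution. Any two rows of $P_i$ are at total variation distance at most $1-\alpha$. By coupling, every row of $P_i^{r-1}$ is within distance $(1-\alpha)^{r-1}$ of $\pi_i$. The entries of $P_i$ are at most $1/(\alpha M)$, so
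\begin{equation}\label{eq:mix}
|P_i^r(g',g)-\pi_i(g)|\le\frac{(1-\alpha)^{r-1}}{\alpha M}\le\frac{\alpha}{16M}\qquad\text{for all }g,g'.
\end{equation}

Call $g$ \emph{$i$-mobile} if $\pi_i(g)\ge\alpha/(8M)$. The other frames have $\pi_i$-measure at most $\alpha/8$. Since $\pi_i$ is an average of the rows of $P_i$, there is a frame $g^{(i)}$ such that all but at most $\alpha M/8$ members of $A_i(g^{(i)})$ are $i$-mobile.

\medskip
{\bf Step 2: the exchange.} Let $\{u,u'\}$ be a collision. For $S\subset V$, put $\kappa(S):=1_{u\in S}-1_{u'\in S}$. This function is not constant on $E_1$. Indeed, it is non-negative on the edges at $u$ and non-positive on those at $u'$; and if it vanished on $E_1$, then $\{u,u'\}$ would be a component of the connected graph $(V,E_1)$, which has at least $M\ge 2$ edges. Choose $e\in E_1$ with $\kappa(e)\ne\kappa(C_0)$, and put
$$c_v:=1_{v\in e}-1_{v\in C_0},\qquad W:=e\cup\{u,u'\}\cup C_0\cup\dots\cup C_4.$$
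Thus $|W|\le14$. We seek a frame $g$ with the following properties, where $d:=x_0(g)-f(e)$.
\begin{enumerate}
\item The frame $g$ is $i$-mobile for $i=1,\dots,4$.
\item If $c_v\ne0$, then $s_f(v)+c_vd\notin\Sigma$.
\item If $c_v=1$ and $c_{v'}=-1$, then $s_f(v)+d\ne s_f(v')-d$.
\item The edge $e$ is not in $g$, and $h_i(g)\cap W=C_i$ for $0\le i\le4$.
\end{enumerate}
Property (2) and membership of all four sets $A_i(g^{(i)})$ together form a test with at most twelve triples. At least $\alpha M$ frames pass it, and at least $\alpha M/2$ of these satisfy (1). Properties (3) and (4) exclude at most $5+70\eta M$ frames. So $g$ exists if $\eta$ is small.

Exchange the labels of $e$ and $h_0(g)$. By (4), $d\ne0$ and $\kappa(h_0(g))=\kappa(C_0)$, so the sums at $u$ and $u'$ now differ. Each vertex $v$ outside $h_0(g)\setminus W$ has its sum changed by $c_vd$. By (2) and (3), every new collision involves a vertex of $h_0(g)\setminus W$.

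\medskip
{\bf Step 3: the cyclic shifts.} We remove the new collisions by means of the following claim.

\begin{claim}\label{claim:shift}
Let $1\le i\le4$. Let $f'$ be a labeling which differs from $f$ on at most $K$ edges and agrees with $f$ on $h_i(g)$. We can permute the labels of $h_i(g)$ and of $r$ edges of other frames so that no collision is created, and so that afterwards no vertex of $h_i(g)\setminus W$ collides with a vertex outside this set.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:shift}]
For a sequence $(g_1,\dots,g_r)$ of frames, put $g_0=g_{r+1}=g$ and $J_k:=h_i(g_k)\setminus C_i$. By (4), $J_0=h_i(g)\setminus W$. We intend to give $h_i(g_k)$ the label $x_i(g_{k+1})$ for $0\le k\le r$. The intended new sums on the sets $J_k$ form the sets
\begin{align*}
S_0&:=\{s_{f'}(v)-x_i(g)+x_i(g_1):v\in J_0\},\\
S_k&:=\{s_f(v)-x_i(g_k)+x_i(g_{k+1}):v\in J_k\}\qquad(1\le k\le r).
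\end{align*}

As (a) fails, at least $\alpha M$ choices of $g_1$ give $S_0\cap\Sigma=\emptyset$. Since $g$ is $i$-mobile, \eqref{eq:mix} gives $P_i^r(g_1,g)\ge\alpha/(16M)$ for each of them. A single walk of length $r$ has probability at most $(\alpha M)^{-r}$. Consequently, at least $\alpha^{r+2}M^r/16$ sequences have all of $S_0,\dots,S_r$ disjoint from $\Sigma$.

Let $U$ be the set of vertices of the edges on which $f'$ and $f$ differ, so that $|U|\le2K$. We show that all but $O_r(\eta)M^r$ of the $M^r$ sequences satisfy the following conditions.
\begin{itemize}
\item The frames $g_0,\dots,g_r$ are distinct, and $f'=f$ on each $h_i(g_k)$.
\item The sets $J_0,\dots,J_r$ are pairwise disjoint, and $J_1,\dots,J_r$ avoid $U$.
\item The sets $S_0,\dots,S_r$ are pairwise disjoint and avoid $s_{f'}(U)$.
\end{itemize}
The first condition excludes $O_r(M^{r-1})$ sequences, and $1/M\le\eta$. The second excludes $O_r(\eta)M^r$ sequences, by regularity.

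For the third, note that $S_k$ has at most two elements and depends only on the coordinates in
$$I_k:=\{k,k+1\}\cap\{1,\dots,r\}.$$
Let one of these coordinates vary, with all others fixed. Then a prescribed number lies in $S_k$ for at most $\eta M$ choices. For the coordinate $k$ this holds because (b) fails. For the coordinate $k+1$ there are at most $2\le\eta M$ choices, since the labels are distinct. As $r\ge2$, the sets $I_0,\dots,I_r$ are non-empty and distinct. So for $k\ne k'$, some coordinate belongs to exactly one of $I_k$ and $I_{k'}$. It follows that the third condition also excludes only $O_r(\eta)M^r$ sequences.

For small $\eta$, some sequence satisfies the three conditions and has all $S_k$ disjoint from $\Sigma$. Perform the shift along it. By regularity, the result is a labeling. A vertex of $C_i$ lies in all the edges involved, so its sum does not change. Thus only the sums on $J_0,\dots,J_r$ change. Those on $J_k$ are translated by a common amount and land in $S_k$. The sets $S_k$ are disjoint from each other and from $s_{f'}(V)\subset\Sigma\cup s_{f'}(U)$. This proves the claim.
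\end{proof}

Apply Claim \ref{claim:shift} once to each distinct edge among $h_1(g),\dots,h_4(g)$. Each of these edges still has its original label when its turn comes, and at most $K$ labels are changed in total.

Let $z\in h_0(g)\setminus W$ and $y\ne z$. By (S), one of the sets $h_i(g)\setminus W$ with $1\le i\le4$ contains exactly one of $z,y$: use the first part of (S) if $y\in W$, and the second part otherwise. Hence $z$ and $y$ do not collide at the end. All collisions created in Step 2 have therefore disappeared, the shifts have created none, and $\{u,u'\}$ is no longer a collision. This improves $f$, contrary to our assumption.
\end{proof}

\end{document}
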